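\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\def\BN{\mathbb N}\def\BZ{\mathbb Z}\def\BR{\mathbb R}\def\BC{\mathbb C}\def\BT{\mathbb T}
\def\Ga{\Gamma}\def\ga{\gamma}\def\La{\Lambda}\def\l{\lambda}\def\d{\delta}
\def\ve{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\def\Pf{\operatorname{Pf}}\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\one{\mathbf 1}

\begin{document}
\title{Growth rates of classical spin networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garoufalidis and van der Veen proved that the rescaled evaluations of a classical spin network have an asymptotic expansion, and asked what its growth rates are. We prove:
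(a) for every connected loopless network with strict triangle inequalities, the growth rates of modulus one that occur after a fixed shift of the colors are exactly the exponentiated total mean curvatures of its Euclidean realizations (up to sign if there are odd colors), with no rigidity hypothesis;
(b) for almost all colorings no shift is needed, so their mean curvature conjecture holds for almost all convex polyhedra;
(c) every bridgeless graph has a flow of unit vectors in $\BR^3$, as conjectured by Jain; and
(d) the volume conjecture for classical spin networks holds for every bridgeless cubic graph after a fixed shift of the colors.
We do not remove the shift in (d).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Spin networks and their asymptotics}
A spin network $(\Ga,\ga)$ is a cubic ribbon graph $\Ga$ whose edges are colored by natural numbers, which stand for representations of $\mathrm{SU}(2)$. Its evaluation generalizes the $6j$-symbol. For large colors the $6j$-symbol oscillates at a rate given by the total mean curvature of a Euclidean tetrahedron. This was predicted by Ponzano and Regge and proved by Roberts \cite{Ro}.

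The main theorem of Garoufalidis and van der Veen \cite{GV} covers all networks. It says that the evaluations of $(\Ga,n\ga)$ form a sequence of \emph{Nilsson type}: they have an asymptotic expansion
\begin{equation}\label{eq.nilsson}
\sum_{\l,\alpha,\beta}S_{\l,\alpha,\beta}\,\l^n n^\alpha(\log n)^\beta\,h_{\l,\alpha,\beta}(1/n).
\end{equation}
The sum is finite, the constants $S$ are nonzero, and the $h$ are formal power series with constant term $1$. The \emph{growth rates} $\l$ are algebraic numbers with a common modulus. The theorem does not identify them, nor their modulus. These are the subject of this paper.

\subsection{Evaluations and realizations}
Unless we say otherwise, $\Ga$ is connected and has no loops. It has $V$ vertices and $E$ edges. For a half-edge $h$, let $\bar h$ be the other half of its edge, and let $h^+,h^-$ be the next and the previous half-edge at its vertex. A quantity attached to an edge is also attached to its two halves. For $m\in\BZ^E$ we put $|m|=\sum|m_e|$ and $z^m=\prod z_e^{m_e}$, and we write $\one=(1,\dots,1)$.

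Let $s_v=\frac12\sum_{h\in v}\ga_h$. A coloring is \emph{admissible} if $s_v\in\BZ$ and $\ga_h\le s_v$ for all $h\in v$. We call it \emph{strict} if moreover $\ga_h<s_v$. The Penrose evaluation replaces an edge of color $a$ by the signed sum of all permutations of $a$ strands, joins the strands at the vertices, and gives each closed loop the value $-2$. Dividing it by $\prod_v\prod_{h\in v}(s_v-\ga_h)!$ gives the \emph{standard evaluation} $\la\Ga,\ga\ra$. The \emph{unitary evaluation} is
\[
\la\Ga,\ga\ra^U=\frac{\la\Ga,\ga\ra}{\Theta(\ga)},\qquad
\Theta(\ga)^2=\prod_v\frac{(s_v+1)!}{\prod_{h\in v}(s_v-\ga_h)!}.
\]

\begin{definition}
Let $\ga$ be strict. A \emph{realization} of $(\Ga,\ga)$ assigns a unit vector $p_h\in\BR^3$ to each half-edge so that
\[
p_{\bar h}=-p_h,\qquad \sum_{h\in v}\ga_hp_h=0\quad\text{for every vertex }v.
\]
Realizations that differ by a rotation are identified. For $h\in v$ let $N_h$ be the unit vector in the direction of $p_h\times p_{h^+}$; it depends only on $v$. The \emph{dihedral angle} $\phi_e\in\BR/2\pi\BZ$ is the angle of the rotation about $p_h$ that takes $N_h$ to $N_{\bar h}$, where $h$ is either half of $e$. The \emph{total mean curvature} is
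\[
M(p)=\tfrac12\sum_e\ga_e\phi_e.
\]
It is defined modulo $\pi$, and modulo $2\pi$ when all colors are even. We call $p$ \emph{infinitesimally rigid} if every first order deformation of it through realizations is an infinitesimal rotation.
\end{definition}

For planar $\Ga$, a realization is a map of the dual triangulation to $\BR^3$ with edge lengths $\ga$. It may cross itself and it may be flexible. For a convex polyhedron $\Pi$ the $\phi_e$ are the exterior dihedral angles. Taking them in $(0,\pi)$ defines the real number $M(\Pi)$.

\subsection{Three problems}
The following problems are posed in \cite[Sec.~1.6, 4.2, 5]{GV}. We state the last one in the form given to it by Abdesselam \cite{Ab}.

\begin{problem}\label{prob.geom}
Describe the growth rates of $\la\Ga,n\ga\ra^U$ geometrically.
\end{problem}

\begin{problem}[Mean curvature conjecture]\label{prob.mc}
Let $\Ga$ be planar, oriented counterclockwise, and dual to a convex polyhedron $\Pi$ with triangular faces and edge lengths $\ga$. Show that $e^{\pm iM(\Pi)}$ are growth rates of $\la\Ga,n\ga\ra^U$.
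\end{problem}

\begin{problem}[Volume conjecture]\label{prob.vol}
Let $\Ga$ be bridgeless. Show that $\la\Ga,2n\one\ra^U$ has growth rates of modulus one. Equivalently, $\limsup|\la\Ga,2n\one\ra|^{1/n}=3^E$.
\end{problem}

Abdesselam \cite{Ab} proved the upper bound $|\la\Ga,\ga\ra^U|\le1$, and solved Problem \ref{prob.vol} for prisms. Problem \ref{prob.mc} is examined in \cite{GV} for networks built from tetrahedra and, experimentally, for the cube. The closest earlier work on Problem \ref{prob.geom} is by Costantino and March\'e \cite{CM}. They found the leading term of the \emph{square} of the evaluation under two hypotheses: all realizations are infinitesimally rigid, and certain further determinants do not vanish. They asked when these hypotheses hold, in particular for convex polyhedra. The first one already fails for the regular cube.

\subsection{A solution to Problem \ref{prob.geom} up to a shift}
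A \emph{shift} is a vector $\d\in\BZ^E$ whose sum at each vertex is even. If $\ga$ is strict, then $n\ga+\d$ is admissible for large $n$. Let $\La_\d$ be the set of growth rates of modulus one of $\la\Ga,n\ga+\d\ra^U$.

\begin{theorem}\label{thm.main}
Let $\ga$ be strict. For each shift $\d$ the sequence $\la\Ga,n\ga+\d\ra^U$ is of Nilsson type, and it decays exponentially if $\La_\d$ is empty. If all colors of $\ga$ are even, then
\[
\bigcup_\d\La_\d=\{e^{iM(p)}: p\text{ is a realization of }(\Ga,\ga)\}.
\]
For general $\ga$, the two sides agree after squaring their elements.
\end{theorem}

Nothing is assumed about the set of realizations, which may be singular and of positive dimension. The inclusion $\subset$ applies in particular to the unshifted sequence of \cite{GV}. For the opposite inclusion the shift can usually be dropped. Below, \emph{almost all} means outside a set of density zero, when colorings are ordered by $|\ga|$.

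\begin{theorem}\label{thm.generic}
{\rm(a)} Let $\ga$ be strict and let $p$ be an infinitesimally rigid realization. Suppose that no other realization has the same total mean curvature modulo $\pi$. Then $\La_0$ contains a number $\l_p=\pm e^{iM(p)}$. The terms of \eqref{eq.nilsson} with this growth rate add up to $\l_p^nn^{(3-E)/2}(S_p+O(1/n))$, where $S_p\ne0$.

{\rm(b)} Fix $\Ga$. For almost all admissible $\ga$ there are finitely many realizations, and {\rm(a)} applies to each. For these $\ga$,
\[
\la\Ga,n\ga\ra^U=n^{(3-E)/2}\Big(\sum_pS_p\l_p^n+O(1/n)\Big).
\]
\end{theorem}

\subsection{A solution to Problem \ref{prob.mc} for almost all polyhedra}
\begin{theorem}\label{thm.convex}
Let $\Ga,\ga,\Pi$ be as in Problem \ref{prob.mc}, with $\ga$ admissible.

{\rm(a)} There is a shift $\d$ with $e^{\pm iM(\Pi)}\in\La_\d$.

{\rm(b)} One can take $\d=0$ if no other realization has total mean curvature $M(\Pi)$ modulo $\pi$.

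{\rm(c)} For fixed $\Ga$, the edge lengths of such polyhedra form an open cone. The mean curvature conjecture holds for almost all admissible points of this cone.
\end{theorem}

\subsection{A solution to Problem \ref{prob.vol} up to a shift}
A realization of the coloring $2\cdot\one$ is a flow on $\Ga$ whose values are unit vectors in $\BR^3$. By Theorem \ref{thm.main}, the volume conjecture therefore implies that every bridgeless cubic graph has such a flow. That statement is Jain's unit vector flow conjecture \cite{Ja}; see \cite{HMM} for recent partial results. We prove it.

\begin{theorem}\label{thm.flow}
Every finite bridgeless graph has a flow with values in the unit sphere of $\BR^3$.
\end{theorem}

Jain made a second conjecture, which together with this one would give Tutte's $5$-flow conjecture. The second one is false \cite{Ul}, so we claim nothing about $5$-flows.

\begin{theorem}\label{thm.vol}
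For every connected bridgeless cubic ribbon graph $\Ga$ there is a shift $\d$ such that $\la\Ga,2n\one+\d\ra^U$ has growth rates of modulus one. Moreover, there is a constant $C$ such that
\[
\max_{|m-2n\one|\le C}|\la\Ga,m\ra^U|\ge n^{-C}\ \text{ for all large }n,\qquad
\lim_{n\to\infty}\ \max_{|m-2n\one|\le C}|\la\Ga,m\ra|^{1/n}=3^E.
\]
\end{theorem}

Problem \ref{prob.vol} as stated, with $\d=0$, remains open. So does Problem \ref{prob.mc} for the polyhedra excluded in Theorem \ref{thm.convex}(b). We return to this in Section \ref{sec.challenges}.

\subsection{Sources of the methods}
The link between realizations and zeros of the cycle polynomial was found by Bonzom and Livine \cite{BL}, following \cite{BCL}, and was proved by Lis \cite{Lis}. The norm estimate and the $\mathrm{SU}(2)$ connection of Section \ref{sec.poles}, and the sign argument of Section \ref{sub.convex}, are Pfaffian versions of his arguments. We include them because we also need the converse direction, the gradient and a larger zero-free region. The use of Verdier's theorem to continue a diagonal goes back to Duistermaat and van der Kallen \cite{DK}. The proof of Proposition \ref{prop.sing} resembles that of Kashiwara's watermelon theorem, and Section \ref{sub.rigid} is a smooth point computation as in \cite{PW}. Section \ref{sec.flows} is a min-max argument in the style of Lyusternik and Fet, using Bott's cycles in the loop space of $S^3$. It was suggested by the Floer theory of monotone Lagrangians (Entov--Polterovich, J.~Smith, Abouzaid--Diogo), but uses none of it.

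\section{The generating series and its poles}\label{sec.poles}
In this section we write the generating series of evaluations as the inverse square of a Pfaffian. We then match its poles on a certain torus with realizations.

\subsection{A Pfaffian formula}
Let $\Sigma$ be the closed oriented surface determined by the ribbon graph. A \emph{cycle} is a $2$-regular subgraph, possibly empty or disconnected, and we identify it with its indicator vector. An integer vector with even sum at each vertex has a class in $H_1(\Sigma;\BZ/2)$.

Given signs $\ve_h$ with $\ve_{\bar h}=-\ve_h$, define two skew matrices indexed by the half-edges:
\[
(Ax)_h=x_{h^+}-x_{h^-},\qquad (J(z)x)_h=\ve_hz_h^{-1}x_{\bar h}.
\]

\begin{proposition}\label{prop.pf}
There are signs $\ve_h$ and a quadratic form $q$ on $H_1(\Sigma;\BZ/2)$, refining the intersection form, such that the polynomial $P(z)=\sum_c(-1)^{q(c)}z^c$, summed over the cycles, has the following properties.
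\begin{itemize}
\item[(a)] $P(z)=\pm z^{\one}\Pf(A+J(z))$. Hence $P(z)^2=\det(I+J(z)^{-1}A)$.
\item[(b)] $\la\Ga,m\ra=(-1)^{q(m)}[z^m]P(z)^{-2}$ for every admissible $m$.
\item[(c)] The product of the signs $\ve_{h^+}$ along any orbit of $h\mapsto\overline{h^+}$, that is, around any face of $\Ga$, is $-1$.
\end{itemize}
\end{proposition}

\begin{proof}
Replace each vertex of $\Ga$ by a triangle. The resulting graph $\Ga'\subset\Sigma$ has the half-edges as vertices, with short edges $hh^+$ and long edges $h\bar h$. Its perfect matchings correspond to the cycles $c$ of $\Ga$: the matching uses exactly the long edges outside $c$.

We use two results of \cite{CR}. A surface graph with an even number of vertices has a Kasteleyn orientation, in which every face has an odd number of edges directed against its boundary. For such an orientation and a fixed matching $D_0$, the Pfaffian of the weighted skew adjacency matrix is $\pm\sum_D(-1)^{q(D+D_0)}\mathrm{weight}(D)$, where $q$ is a quadratic form refining the intersection form.

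Reversing all edges at a vertex preserves the Kasteleyn property, so we can direct every triangle against its boundary. Reversing all edges of $\Ga'$ changes the Pfaffian only by a sign, so we can assume that the short edges run from $h$ to $h^+$. Put $\ve_h=1$ if the long edge runs from $h$ to $\bar h$. Taking the long edges as $D_0$ gives (a). A face of $\Ga'$ that is not a triangle has even length, so an odd number of its edges run in each direction. Its short edges all run the same way, which gives (c).

The chromatic evaluation formula of \cite[Sec.~2.3]{GV} states that
\[
\la\Ga,m\ra=\sum_L(-1)^{\sum_{\{c,c'\}}L(c)L(c')\,c\cdot c'}\binom{-2}{L}.
\]
Here $L$ runs over the $\BN$-valued functions on nonempty cycles with $\sum L(c)c=m$, the number $c\cdot c'$ is the intersection number modulo $2$, and $\binom{-2}{L}$ is the multinomial coefficient. Since $q$ is quadratic, the exponent is congruent to $q(m)+\sum L(c)q(c)$. The multinomial theorem now gives (b).
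\end{proof}

For planar $\Ga$ we have $q=0$, and (b) is Westbury's formula \cite{We}.

\subsection{A region without zeros}
For the rest of this section $\ga$ may be any point of the open cone $\mathcal W\subset\BR^E$ defined by the strict triangle inequalities. The colors at a vertex are the sides of a triangle. Let $\vartheta_h$ be its angle opposite to $\ga_h$, and put
\[
u_h=\tan(\vartheta_h/2),\qquad r_e=\sqrt{u_hu_{\bar h}},\qquad \nu_h=\sqrt{u_{h^+}u_{h^-}}.
\]
The half-angle formulas give $\nu_h^2=1-\ga_h/s_v$ for $h\in v$. Hence $\nu_v=(\nu_h)_{h\in v}$ is a unit vector in $\BR^3$. We shall study
\[
f(w)=P(rw)^{-2}=\sum_ma(m)w^m,
\]
where $rw$ is the coordinatewise product.

Let $T=\mathrm{diag}(\sqrt{u_h})$ and $B=TAT$. The matrix $B$ is block diagonal, and its block at $v$ is $x\mapsto x\times\nu_v$. Also $TJ(rw)T=J(w)$. Therefore
\begin{equation}\label{eq.B}
P(rw)^2=\det(I+J(w)^{-1}B),\qquad \|B\|=1,\qquad\|J(w)^{-1}\|=\max_e|w_e|.
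\end{equation}

\begin{lemma}\label{lem.free}
There is a constant $C_0$ with the following property. For every $y\in\BR^E$ with $\ga\cdot y=0$ and $\|y\|\le1$, the function $f$ is holomorphic on the polydisc $|w_e|<e^{y_e-C_0\|y\|^2}$.
\end{lemma}

\begin{proof}
The computation \eqref{eq.B} can be made with any positive weights $u'_h$. The block at $v$ then has norm $(\sum_{h\in v}u'_hu'_{h^+})^{1/2}$. If these norms are at most $1$, then $P(z)\neq0$ whenever $|z_e|^2<u'_hu'_{\bar h}$ for all $e$.

Since $\Ga$ is connected and $\ga\cdot y=0$, there are numbers $j_h=-j_{\bar h}$, linear in $y$, with $\sum_{h\in v}(\ga_hy_h+j_h)=0$ at every vertex. Put $y'_h=y_h+j_h/\ga_h$ and $u'_h=u_he^{y'_h-C_0\|y\|^2}$. Then
\[
\sum_{h\in v}u'_hu'_{h^+}=e^{-2C_0\|y\|^2}\Big(1+\frac1{s_v}\sum_{h\in v}\ga_hy'_h+O(\|y\|^2)\Big).
\]
The linear term vanishes, so this is at most $1$ when $C_0$ is large. Finally, $y'_h+y'_{\bar h}=2y_e$.
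\end{proof}

\subsection{Zeros on the torus}
Let $\BT=\{w:|w_e|=1\text{ for all }e\}$ and $Z=\{w\in\BT:P(rw)=0\}$. Let $\mathcal C$ be the finite group of vectors $\zeta_e=\eta_v\eta_{v'}$, where $v,v'$ are the ends of $e$ and $\eta_v=\pm1$. If $m$ has even sum at each vertex, then $\zeta^m=1$ for $\zeta\in\mathcal C$. In particular $P$ is invariant under $\mathcal C$.

\begin{proposition}\label{prop.zeros}
{\rm(a)} There is a bijection between $Z/\mathcal C$ and the set of realizations, under which $w_e^2=e^{-i\phi_e}$.

{\rm(b)} At each point of $Z$, the vector $(w_e\partial_{w_e}P(rw))_e$ is a nonzero multiple of $\ga$.
\end{proposition}

\begin{proof}
Let $w\in\BT$. It lies in $Z$ exactly when $Bx=-J(w)x$ has a nonzero solution. As $J(w)$ is unitary, any solution has $\|Bx\|=\|x\|$. So each block $x_v$ lies in the complexification of the plane $\nu_v^\perp$.

Project the basis vector indexed by $h\in v$ to this plane. The projection has length $(\ga_h/s_v)^{1/2}$. Call its direction $\mathbf a_h$ and put $\mathbf b_h=\nu_v\times\mathbf a_h$. Then
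\[
\xi_h:=\ga_h^{-1/2}\binom{x_h}{(Bx)_h}=s_v^{-1/2}\binom{\mathbf a_h\cdot x_v}{\mathbf b_h\cdot x_v}.
\]
We have
\[
\mathbf a_h\cdot\mathbf a_{h^+}=-\sqrt{\frac{(s_v-\ga_h)(s_v-\ga_{h^+})}{\ga_h\ga_{h^+}}}=-\sin\frac{\vartheta_{h^-}}2,
\]
and $\mathbf b_h\cdot\mathbf a_{h^+}$ is a positive multiple of $\nu_{h^-}$. So the frame at $h^+$ is the frame at $h$ turned through $(\pi+\vartheta_{h^-})/2$. With $\sigma_1,\sigma_2,\sigma_3$ the Pauli matrices, this fact and the equation $Bx=-J(w)x$ become
\begin{equation}\label{eq.conn}
\begin{aligned}
\xi_{h^+}&=\mathsf R_h\xi_h,&\qquad \mathsf R_h&=e^{i(\pi+\vartheta_{h^-})\sigma_2/2},\\
\xi_{\bar h}&=\mathsf S_h\xi_h,&\qquad \mathsf S_h&=\ve_h\begin{pmatrix}0&-w_h\\ w_h^{-1}&0\end{pmatrix}.
\end{aligned}
\end{equation}
Conversely, every solution of \eqref{eq.conn} comes from a unique solution $x$.

These matrices define an $\mathrm{SU}(2)$ connection on $\Ga'$, with trivial holonomy around each triangle. An element of $\mathrm{SU}(2)$ that fixes a nonzero vector is the identity. Hence $w\in Z$ if and only if there are $g_h\in\mathrm{SU}(2)$ with
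\begin{equation}\label{eq.g}
g_{h^+}=\mathsf R_hg_h,\qquad g_{\bar h}=\mathsf S_hg_h.
\end{equation}
In that case the $g_h$ are unique up to a common right factor, and the kernel of $B+J(w)$ has dimension two.

(a) Identify $\BR^3$ with the span of the Pauli matrices, and put
\[
p_h=g_h^{-1}\sigma_3g_h,\qquad N_h=-g_h^{-1}\sigma_2g_h.
\]
Writing $w_h=e^{i\psi}$, one computes
\begin{gather*}
\mathsf R_h^{-1}\sigma_3\mathsf R_h=-\cos\vartheta_{h^-}\,\sigma_3-\sin\vartheta_{h^-}\,\sigma_1,\qquad \mathsf R_h^{-1}\sigma_2\mathsf R_h=\sigma_2,\\
\mathsf S_h^{-1}\sigma_3\mathsf S_h=-\sigma_3,\qquad
\mathsf S_h^{-1}\sigma_2\mathsf S_h=\cos2\psi\,\sigma_2+\sin2\psi\,\sigma_1.
\end{gather*}
The first line says that $p_{h^+}$ is $p_h$ turned about $N_h$ through the exterior angle $\pi-\vartheta_{h^-}$. So the vectors $\ga_hp_h$ at a vertex form a triangle with normal $N_h$. The second line says that $p_{\bar h}=-p_h$ and $\phi_e=-2\psi$. Thus $p$ is a realization.

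Conversely, the frames $(p_h,N_h)$ of a realization determine the $g_h$ up to sign. At each vertex there are exactly two choices of signs that satisfy the first equation in \eqref{eq.g}. The element $g_{\bar h}g_h^{-1}$ anticommutes with $\sigma_3$, so it equals $\mathsf S_h$ for a unique $w_e$ of modulus one. Changing the choices at the vertices changes $w$ by an arbitrary element of $\mathcal C$.

(b) Let $x,x'$ be a basis of the kernel. At a skew matrix of corank two, the derivative of the Pfaffian in a direction $Y$ is a fixed nonzero multiple of $x^TYx'$. For $Y=w_e\partial_{w_e}J(w)$ this equals
\[
-\ve_hw_e^{-1}(x_hx'_{\bar h}-x_{\bar h}x'_h)=x_h(Bx')_h-(Bx)_hx'_h=\ga_e\det(\xi_h,\xi'_h).
\]
By \eqref{eq.conn}, the determinant is nonzero and independent of $h$.
\end{proof}

Next we translate rigidity. Consider the $\BR^3$-valued flows on $\Ga$ whose three values at each vertex span a plane. Modulo rotations they form an analytic manifold $\mathcal Y$ of dimension $3(E-V+1)-3=E$. Taking lengths gives a proper analytic map $\ell:\mathcal Y\to\mathcal W$. Its fiber over $\ga$ is the set of realizations, and $p$ is infinitesimally rigid exactly when $d\ell$ is invertible at $p$.

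\begin{lemma}\label{lem.gauss}
Let $w\in Z$ correspond to an infinitesimally rigid realization. Then the map $\mathcal G(z)=[z_e\partial_eP(z)]_e$ from $\{P=0\}$ to $\mathbb{CP}^{E-1}$ is a local biholomorphism at $rw$.
\end{lemma}

\begin{proof}
The hypersurface is smooth at $rw$ by Proposition \ref{prop.zeros}(b). The realization varies analytically with $\ga'\in\mathcal W$ near $\ga$, and hence so does a zero $z(\ga')=r(\ga')w(\ga')$. By Proposition \ref{prop.zeros}(b) again, $\mathcal G(z(\ga'))=[\ga']$. So the image of $d\mathcal G$ contains the tangent space of $\mathbb{RP}^{E-1}$. Being complex linear, $d\mathcal G$ is onto, and its source and target have the same dimension.
\end{proof}

\section{Asymptotic expansions}
Here we prove Theorems \ref{thm.main} and \ref{thm.generic}. The difficulty in the first is that the contribution of a flexible realization cannot be computed, and that contributions may cancel. We avoid computing them by treating all shifts at once.

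\subsection{Growth rates and singularities}
Let $\ga$ be a strict coloring. For $\d\in\BZ^E$ put
\[
\Phi_\d(t)=\sum_{n\in\BZ}a(n\ga+\d)\,t^n,
\]
where $a(m)=0$ for $m\notin\BN^E$. This series is zero unless $\d$ is a shift. By Lemma \ref{lem.free} with $y=0$, it converges for $0<|t|<1$. Let $K=\{\kappa\in\BT:\kappa^\ga=1\}$, with its Haar probability measure. The characters of $\BT$ that are trivial on $K$ are the multiples of $\ga$. So for $0<|w_e|<1$,
\begin{equation}\label{eq.avg}
\Phi_\d(w^\ga)=\int_Kf(\kappa w)(\kappa w)^{-\d}\,d\kappa.
\end{equation}

\begin{lemma}\label{lem.dict}
For each shift $\d$ the sequence $\la\Ga,n\ga+\d\ra^U$ is of Nilsson type, and
\[
\La_\d=\{\epsilon/t_0:\ |t_0|=1,\ \Phi_\d\text{ is singular at }t_0\}.
\]
Here $\epsilon=\pm1$ depends only on $\ga$ and $\d$, and $\epsilon=1$ if $\ga$ is even or $\Ga$ is planar. If $\La_\d$ is empty, the sequence decays exponentially.
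\end{lemma}

\begin{proof}
The series $\sum_{n\ge0}([z^{n\ga+\d}]P^{-2})t^n$ has integer coefficients and a positive radius of convergence. It is holonomic, being a diagonal of a rational function \cite{Li}. So it is a $G$-function. Its singularities are then regular, and its coefficients are of Nilsson type \cite[Prop.~2.5]{Ga}.

The expansion is obtained by transferring, term by term, the local expansions at the singular points $t_0$ on the circle of convergence \cite[Ch.~VI]{FS}. A term $(1-t/t_0)^\mu\log^k(1-t/t_0)$ that is not holomorphic has coefficients asymptotic to a nonzero multiple of $t_0^{-n}n^{-\mu-1}(\log n)^{k'}$. Here $k'=k-1$ if $\mu\in\BN$, and $k'=k$ otherwise. Hence the growth rates are exactly the numbers $1/t_0$.

We have $(-1)^{q(n\ga+\d)}=\pm\epsilon^n$, because $q$ is quadratic. Also
\[
\prod_{h\in v}\Big(\frac{s_v}{s_v-\ga_h}\Big)^{s_v-\ga_h}=\prod_{h\in v}(u_{h^+}u_{h^-})^{-(s_v-\ga_h)}=\prod_{h\in v}u_h^{-\ga_h}.
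\]
So Stirling's formula gives $\Theta(n\ga+\d)\sim r^{-n\ga}(c_0+c_1/n+\cdots)$ with $c_0>0$. By Proposition \ref{prop.pf}(b), the unitary evaluation is therefore $\epsilon^na(n\ga+\d)$ times a Stirling series in $1/n$ with nonzero constant term.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}
We first show that regularity of all the $\Phi_\d$ at a point is automatically uniform in $\d$.

\begin{lemma}\label{lem.uniform}
Let $|t_0|=1$. Suppose that each $\Phi_\d$ extends holomorphically to some neighborhood of $t_0$. Then there are a disc $D$ centered at $t_0$ and a constant $L_0$ such that every $\Phi_\d$ extends to $D$ and satisfies $|\Phi_\d|\le e^{L_0(1+|\d|)}$ there.
\end{lemma}

\begin{proof}
Let $X=\{w\in(\BC^*)^E:P(rw)\ne0\}$, and let $X_t$ be the fiber over $t$ of the map $w\mapsto w^\ga$ on $X$. A morphism of complex algebraic varieties is a locally trivial topological fibration over a Zariski open dense subset of its target \cite[Cor.~5.1]{Ve}. So there is a small disc $D'$ centered at $t_0$ such that $X$ fibers over $D'\setminus\{t_0\}$.

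Formula \eqref{eq.avg} expresses $\Phi_\d(t)$, for $|t|<1$, as the integral of $f(w)w^{-\d}\omega$ over the compact cycle $Kw\subset X_t$. Here $\omega$ is a translation invariant holomorphic form of top degree on the fibers. Neither the cycle nor $\omega$ depends on $\d$.

Transport the homology class of this cycle along a path in $D'\setminus\{t_0\}$ to a point $t_1$, and represent it by a compact cycle $c\subset X_{t_1}$. For small $\tau\in\BC$, the cycle $e^\tau c$ lies in $X$ and represents the transported class over $t_1e^{|\ga|\tau}$. The integral of $f(w)w^{-\d}\omega$ over $e^\tau c$ is holomorphic in $\tau$. By compactness of $c$, it is bounded by $e^{L_1(1+|\d|)}$ for small $\tau$, where $L_1$ and the range of $\tau$ do not depend on $\d$. So $\Phi_\d$ continues along every path in $D'\setminus\{t_0\}$, with a bound of this form near the end of the path.

By hypothesis $\Phi_\d$ has no monodromy and no singularity at $t_0$. Hence it is holomorphic on all of $D'$. Take a smaller concentric disc $D$. Finitely many of the above neighborhoods cover $\partial D$, and the maximum principle extends the bound to $D$.
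\end{proof}

\begin{proposition}\label{prop.sing}
Let $|t_0|=1$. Some $\Phi_\d$ is singular at $t_0$ if and only if $t_0=w_0^\ga$ for some $w_0\in Z$.
\end{proposition}

\begin{proof}
Choose $w_0\in\BT$ with $w_0^\ga=t_0$. If the coset $Kw_0$ misses $Z$, then \eqref{eq.avg} with $w=e^\tau w_0$ continues every $\Phi_\d$ to a neighborhood of $t_0$.

Conversely, suppose that $w_0\in Z$ and that no $\Phi_\d$ is singular at $t_0$. For $\re\tau<0$ put
\[
G_\d(\tau)=\sum_{m\in\d+\BZ\ga}a(m)(e^\tau w_0)^m=(e^\tau w_0)^\d\,\Phi_\d(t_0e^{|\ga|\tau}).
\]
This depends only on $\d$ modulo $\ga$, and
\begin{equation}\label{eq.sum}
f(e^\tau w_0)=\sum_{\d\in\BZ^E/\BZ\ga}G_\d(\tau).
\end{equation}
Let $d(\d)$ be the Euclidean distance from $\d$ to the line $\BR\ga$. We bound $G_\d$ in two ways.

Each class modulo $\ga$ has a representative with $|\d|=O(1+d(\d))$. So Lemma \ref{lem.uniform} gives positive constants $\eta,L,C$ such that all $G_\d$ are holomorphic near the square $|\re\tau|,|\im\tau|\le\eta$, and
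\begin{equation}\label{eq.up}
|G_\d(\tau)|\le Ce^{Ld(\d)}\quad\text{on this square.}
\end{equation}

Next fix a small $\sigma>0$ and put $b=(2C_0)^{-1/2}$. For $y\perp\ga$ with $\|y\|=b\sqrt\sigma$, Lemma \ref{lem.free} and Cauchy's estimate give $|a(m)|\le C_\sigma e^{-m\cdot y+3\sigma|m|/4}$, uniformly in $y$. If $m\in\d+\BZ\ga$, then $m\cdot y=\d\cdot y$. Choosing $y$ to maximize $\d\cdot y$, we get
\begin{equation}\label{eq.down}
|G_\d(\tau)|\le C'_\sigma e^{-b\sqrt\sigma\,d(\d)}\quad\text{for }\re\tau=-\sigma.
\end{equation}

Now consider the rectangle $-\sigma\le\re\tau\le\eta$, $|\im\tau|\le\eta$, and the polynomial
\[
k(\tau)=(L+2)\eta^{-2}(\tau^2-2\eta\tau).
\]
On the top, bottom and right sides, $\re k\le-L-2+O(\sigma)$. On the left side, $\re k\le O(\sigma)$. Since $\sqrt\sigma$ dominates $\sigma$, we can fix $\sigma$ so small that \eqref{eq.up} and \eqref{eq.down} give
\[
|G_\d(\tau)e^{d(\d)k(\tau)}|\le C''e^{-2\rho\,d(\d)}
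\]
on the whole boundary, with $C''$ and $\rho>0$ independent of $\d$. By the maximum principle the same bound holds inside.

As $k(0)=0$, we obtain $|G_\d|\le C''e^{-\rho\,d(\d)}$ on a fixed neighborhood of $0$. These bounds are summable over $\BZ^E/\BZ\ga$. So \eqref{eq.sum} stays bounded as $\tau$ increases to $0$. This is impossible, because $f(e^\tau w_0)=P(e^\tau rw_0)^{-2}$ and $P(rw_0)=0$.
\end{proof}

If $w\in Z$ corresponds to $p$, then Proposition \ref{prop.zeros}(a) gives $w^{-2\ga}=e^{2iM(p)}$, and $w^{-\ga}=e^{iM(p)}$ when $\ga$ is even. Theorem \ref{thm.main} now follows from Lemma \ref{lem.dict} and Proposition \ref{prop.sing}. \qed

\subsection{Proof of Theorem \ref{thm.generic}(a)}\label{sub.rigid}
Let $w_0\in Z$ correspond to $p$, and put $t_0=w_0^\ga$. The hypothesis on $M(p)$ implies that $Kw_0\cap Z=\mathcal Cw_0$. Near $w_0$ use the coordinates $w=w_0e^{\tau\one+i\theta}$, with $\tau\in\BC$ and $\theta\in\ga^\perp\otimes\BC$. By Proposition \ref{prop.zeros}(b), $P(rw)$ is a unit times $Q(\theta)-\tau$, where $Q(0)=0$ and $dQ(0)=0$. Lemma \ref{lem.gauss} says that the Hessian of $Q$ at $0$ is invertible. For real $\theta$ we have $\re Q\ge0$, since $f$ has no poles in the open unit polydisc.

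Near $w_0$ write
\[
f=\frac{f_2(\theta)}{(Q-\tau)^2}+\frac{f_1(\theta)}{Q-\tau}+\text{(holomorphic)},\qquad f_2(0)\ne0.
\]
Let $\chi(\theta)$ be a smooth cutoff with small support, equal to $1$ near $0$. The points of $\mathcal Cw_0$ contribute equally to \eqref{eq.avg}. So, modulo functions holomorphic at $\tau=0$, the function $\Phi_0(t_0e^{|\ga|\tau})$ is a nonzero multiple of
\[
\int_0^\infty e^{s\tau}I(s)\,ds,\qquad I(s)=\int_{\ga^\perp}\chi\,(sf_2+f_1)\,e^{-sQ}\,d\theta\qquad(\re\tau<0).
\]
Stationary phase for complex phases \cite[Thm.~7.7.5]{Ho} gives $I(s)\sim s^\alpha\sum_{j\ge0}I_js^{-j}$, with $I_0\ne0$ and $\alpha=1-(E-1)/2=(3-E)/2$.

The singular part of $\Phi_0$ at $t_0$ therefore consists of the terms $\tau^{j-\alpha-1}$, each multiplied by $\log\tau$ when its exponent lies in $\BN$. The term with $j=0$ has a nonzero coefficient. Transfer, as in Lemma \ref{lem.dict}, gives the assertion with $\l_p=\epsilon/t_0$. \qed

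\subsection{Proof of Theorem \ref{thm.generic}(b)}
If $\Ga$ has an edge cut of size one or two, a realization forces $\ga_e=0$ or $\ga_e=\ga_{e'}$ on the cut. Then almost all colorings have no realization, and Theorem \ref{thm.main} applies. So assume that $\Ga$ is $3$-edge-connected.

In this case $P$ is irreducible. Indeed, $P$ has degree one in each variable, so two nonconstant factors would involve complementary sets of edges, and every cycle would split into a cycle in each set. But any two edges of $\Ga$ lie on a common connected cycle.

By Sard's theorem and properness, the critical values of $\ell:\mathcal Y\to\mathcal W$ form a closed cone of measure zero. The lattice points of such a cone have density zero. So it suffices to work in a small open convex cone over which $\ell$ is a trivial covering. Let $p_1,\dots,p_k$ be its sheets; they are infinitesimally rigid. Choose corresponding zeros $w_j=e^{i\psi_j(\ga)}$, with $\psi_j$ analytic, $\BR^E$-valued and homogeneous of degree zero. Fix $i\ne j$ and put
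\[
\mu(\ga)=\ga\cdot(\psi_j-\psi_i)\equiv M(p_i)-M(p_j)\pmod\pi.
\]
We must show that $\mu(\ga)\notin\pi\BZ$ for almost all admissible $\ga$.

Differentiate $P(r(\ga)w_j(\ga))=0$, use Proposition \ref{prop.zeros}(b), and take imaginary parts. This gives the Schl\"afli identity $\ga\cdot d\psi_j=0$. Hence $\nabla\mu=\psi_j-\psi_i$.

We claim that this gradient is not constant. Otherwise $w_i=\zeta w_j$ for a constant $\zeta\in\BT$, so $P(\zeta z)$ vanishes at all the points $r(\ga)w_j(\ga)$. The local biholomorphism of Lemma \ref{lem.gauss} carries these points to an open subset of $\mathbb{RP}^{E-1}$. So $P(\zeta z)$ vanishes on an open subset of $\{P=0\}$. By irreducibility $P(\zeta z)=P(z)$, that is, $\zeta^c=1$ for every cycle $c$. The ends of an edge $e$ are joined by two disjoint paths that avoid $e$, so $2e=c_1+c_2-c_3$ for three cycles. Thus $\zeta_e^2=1$ for all $e$. Then $p_i$ and $p_j$ have the same dihedral angles, and so they coincide. This proves the claim.

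Choose an edge $e$ such that $\partial_e\mu$ is not constant, and let $\d$ be twice its indicator vector. Fix $N\in\BN$. The points where $l\,\partial_\d\mu\in\pi\BZ$ for some $1\le l\le N$ form a closed cone of measure zero. On a closed subcone disjoint from it, for large $\ga$ and $1\le l\le N$,
\[
\mu(\ga+l\d)-\mu(\ga)=l\,\partial_\d\mu(\ga)+O(1/|\ga|)\notin\pi\BZ.
\]
So among $N+1$ consecutive colorings $\ga+l\d$, at most one has $\mu\in\pi\BZ$. The exceptional colorings thus have upper density at most $1/(N+1)$, for every $N$.

For the remaining colorings, part (a) applies to every realization. By Proposition \ref{prop.sing} there are no other growth rates. \qed

\section{Unit vector flows and the volume conjecture}\label{sec.flows}
View $S^3$ as the group of unit quaternions. Consider a map from a graph to $S^3$ that is geodesic on each edge and whose velocities balance at each vertex. Its velocities, translated to the identity, form an $\BR^3$-valued flow. We use Morse theory to find such maps whose edges are long and of nearly equal length.

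\subsection{Proof of Theorem \ref{thm.flow}}
Let $G$ be a bridgeless graph with $V$ vertices and $E\ge1$ edges, and orient its edges. Each edge lies on a circuit, so there is a real $1$-cycle $\varphi=\sum\varphi_ee$ with all $\varphi_e\ne0$. Let $n$ be a positive even integer.

\emph{The space of maps.} Choose a multiple $m$ of $n$ with $m>En^2+1$, and subdivide each edge into $m$ segments. For a placement $x$ in $S^3$ of the vertices of the subdivided graph, put
\[
\mathcal E(x)=m\sum_{\text{segments }ab}\operatorname{dist}(x_a,x_b)^2.
\]
Where $\mathcal E<E\pi^2n^2+1$, every segment is shorter than $\pi$, so $\mathcal E$ is smooth. Choose a regular value $\beta$ with $E\pi^2n^2<\beta<E\pi^2n^2+1$. Then $X=\{\mathcal E\le\beta\}$ is a compact manifold with boundary. Joining consecutive points by shortest geodesics gives a continuous map $\mathrm{ev}:X\times G\to S^3$.

\emph{A cohomology class.} Let $\eta\in H^2(X;\BR)$ be the slant product of $\mathrm{ev}^*[S^3]$ with $\varphi$. We claim that $\eta^{nE}\ne0$.

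Split each edge into $n$ blocks of $m/n$ segments. Given unit imaginary quaternions $o_{e,j}\in S^2$, map the $j$th block of $e$ to the half circle
\[
s\mapsto(-1)^{j-1}\exp(\pi s\,o_{e,j}),\qquad0\le s\le1.
\]
Since $n$ is even, every edge starts and ends at $1$. The energy is $E\pi^2n^2$, so we have defined a map $(S^2)^{nE}\to X$.

When only $o_{e,j}$ varies, its block sweeps out $S^3$ with degree $\pm1$, and the rest of the graph does not move. So $\eta$ pulls back to $\sum\pm\varphi_e\,\omega_{e,j}$, where $\omega_{e,j}$ generates $H^2$ of the corresponding sphere. The $nE$-th power of this class is $\pm(nE)!\prod_e\varphi_e^n\prod_{e,j}\omega_{e,j}$, which is not zero. This proves the claim.

\emph{A critical point.} It follows that $\mathcal E$ has a critical point in $X$ whose index plus nullity is at least $2nE$. If not, a $C^2$-small perturbation in the interior of $X$ would be a Morse function with all indices below $2nE$. That would force $H^{2nE}(X;\BR)=0$.

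By the first variation formula, this critical point maps each edge to a geodesic $s\mapsto x_e\exp(sY_e)$, $0\le s\le1$, and the outgoing velocities at each vertex sum to zero. Left translation of the vertex to $1$ turns these velocities into the vectors $\pm Y_e$. Hence $(Y_e)$ is a flow with values in $\im\mathbb H=\BR^3$. Put $\ell_e=\|Y_e\|$. Then
\begin{equation}\label{eq.energy}
\sum_e\ell_e^2\le E\pi^2n^2+1.
\end{equation}

\emph{The lengths.} The variations that fix the vertices of $G$ form a subspace of codimension $3V$. On it the Hessian is the direct sum of the Hessians of the edges with fixed ends. A geodesic of length $\ell$ in $S^3$ has index plus nullity $2\lfloor\ell/\pi\rfloor$, and the same holds in the space of broken geodesics \cite[Sec.~14--16]{Mi}. Therefore
\begin{equation}\label{eq.index}
2nE\le3V+\frac2\pi\sum_e\ell_e.
\end{equation}
Combining \eqref{eq.energy} and \eqref{eq.index} gives
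\[
\sum_e(\ell_e-\pi n)^2=\sum_e\ell_e^2-2\pi n\sum_e\ell_e+E\pi^2n^2\le1+3\pi^2Vn.
\]
So all values of the flow $(Y_e/\pi n)$ have length $1+O(n^{-1/2})$. As $n\to\infty$, a subsequence converges to a flow of unit vectors. \qed

\subsection{Proof of Theorem \ref{thm.vol}}
A bridgeless cubic graph has no loops, and $\ga=2\cdot\one$ is strict. It has a realization by Theorem \ref{thm.flow}. So $\La_\d\ne\emptyset$ for some shift $\d$, by Theorem \ref{thm.main}.

Keeping the dominant terms of the expansion, we have
\[
\la\Ga,2n\one+\d\ra^U=n^\alpha(\log n)^\beta\Big(\sum_{j=1}^kS_j\l_j^n+o(1)\Big),
\]
with distinct $\l_j$ of modulus one and $S_j\ne0$. The Vandermonde matrix of the $\l_j$ is invertible. So among any $k$ consecutive large values of $n$, one makes the sum at least a fixed positive constant in modulus. This gives the lower bound $n^{-C}$.

For the limit, note that $r_e=\tan(\pi/6)$, so that $r^{-\ga}=3^E$. The lower bound follows from the previous paragraph and the formula for $\Theta$ in Lemma \ref{lem.dict}. The upper bound holds because each of the finitely many series $\Phi_\d$ involved converges for $0<|t|<1$. \qed

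\section{Convex polyhedra and examples}

\subsection{Proof of Theorem \ref{thm.convex}}\label{sub.convex}
After a reflection, we may assume that the cyclic order at each vertex of $\Ga$ runs counterclockwise around the corresponding face of $\Pi$, seen from outside. The directed sides of the faces then give a realization $p$ whose normals point outward. By Dehn's theorem \cite{De}, a convex polyhedron with triangular faces is infinitesimally rigid.

We need to fix a sign. We claim that $w_e=e^{-i\phi_e/2}$, with $\phi_e\in(0,\pi)$, lies in $Z$. This is a case of \cite[Thm.~1.1]{Lis}, and we recall the reason. Since $\Sigma$ is a sphere, it is enough to show that the connection \eqref{eq.conn} has trivial holonomy around each face of $\Ga$. Such a face corresponds to a vertex of $\Pi$, and the holonomy depends only on the angles of the cone at that vertex. For any convex cone it is $\pm I$, because the frames $(p_h,N_h)$ close up.

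Flatten the cone by linear compression along an interior direction. In the limit the dihedral angles vanish, so $\mathsf S_h=\ve_he^{-i\pi\sigma_2/2}$, and the face angles add up to $2\pi$. The holonomy becomes $(\prod\ve_{h^+})e^{i\pi\sigma_2}$, which is $I$ by Proposition \ref{prop.pf}(c). By continuity it was $I$ all along.

Thus $w\in Z$ and $w^{-\ga}=e^{iM(\Pi)}$. Also $\epsilon=1$ in Lemma \ref{lem.dict}. Proposition \ref{prop.sing} gives a shift with $e^{iM(\Pi)}\in\La_\d$. The conjugate lies in $\La_\d$ as well, because the evaluations are real. This proves (a). Part (b) follows from Section \ref{sub.rigid}. For (c), infinitesimal rigidity makes $\ell$ a local diffeomorphism at $p$, and convexity is an open condition. So the cone is open, and Theorem \ref{thm.generic}(b) applies. \qed

\subsection{The regular tetrahedron and the regular cube}
For the tetrahedron, the restriction of $P$ to the diagonal is
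\[
1+4z^3+3z^4=(1+z)^2(1-2z+3z^2).
\]
The zeros $(1\pm i\sqrt2)/3$ have modulus $3^{-1/2}$. For $\ga=2\cdot\one$ they give the growth rates $e^{\pm6i\arccos(1/3)}$ with exponent $-3/2$, in agreement with \cite[Sec.~4.1]{GV}.

For the cube with $\ga=2\cdot\one$, a realization is a map of the octahedron to $\BR^3$ with equal edge lengths. Suppose first that no two opposite vertices coincide. Then each equator is a rhombus inscribed in a circle, hence a square. So the realization is the regular octahedron or its mirror image, with $M=\pm12\arccos(1/3)$. If two opposite vertices coincide, the octahedron is folded along an equator and is flexible. The four equatorial angles are $\pi$ and the others cancel in pairs, so $M=0$ modulo $2\pi$.

Since $\arccos(1/3)/\pi$ is irrational, Theorem \ref{thm.generic}(a) applies to the two regular realizations. The evaluations are nonnegative \cite[App.~A]{GV}, so $1\in\La_0$ by Pringsheim's theorem. Theorem \ref{thm.main} excludes any other growth rate. Hence
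\[
\La_0=\{1,\ e^{\pm12i\arccos(1/3)}\},
\]
and the last two occur with exponent $-9/2$ and no logarithm. This proves part of the expansion that Zagier obtained from a guessed recursion in \cite[App.~A]{GV}.

\section{Challenges and future directions}\label{sec.challenges}
Problems \ref{prob.mc} and \ref{prob.vol} are now reduced to a question of cancellation. Realizations with the required curvature always exist, and their contributions cannot cancel for every shift. We have not shown that they cannot cancel for $\d=0$. Some cancellation does occur: $\la K_{3,3},2n\one\ra$ vanishes for all odd $n$ \cite[Sec.~2.1]{GV}.

\begin{problem}
For strict $\ga$ with even colors, is $\La_0=\bigcup_\d\La_\d$?
\end{problem}

A positive answer would give Problem \ref{prob.vol} as stated, and Problem \ref{prob.mc} for even colors. Our proof of Proposition \ref{prop.sing} is indirect and gives no bound on the shift, which suggests an easier question.

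\begin{problem}
Bound the shift in Theorem \ref{thm.vol} explicitly in terms of the number of edges.
\end{problem}

\begin{thebibliography}{HMM}
\bibitem[Ab]{Ab} A. Abdesselam, \emph{On the volume conjecture for classical spin networks}, J. Knot Theory Ramifications 21 (2012), arXiv:0904.1734.
\bibitem[BCL]{BCL} V. Bonzom, F. Costantino and E. Livine, \emph{Duality between spin networks and the 2D Ising model}, Comm. Math. Phys. 344 (2016), arXiv:1504.02822.
\bibitem[BL]{BL} V. Bonzom and E. Livine, \emph{2d Ising critical couplings from quantum gravity}, arXiv:2405.01253.
\bibitem[CR]{CR} D. Cimasoni and N. Reshetikhin, \emph{Dimers on surface graphs and spin structures. I}, Comm. Math. Phys. 275 (2007), 187--208.
\bibitem[CM]{CM} F. Costantino and J. March\'e, \emph{Generating series and asymptotics of classical spin networks}, J. Eur. Math. Soc. 17 (2015), arXiv:1103.5644.
\bibitem[De]{De} M. Dehn, \emph{\"Uber die Starrheit konvexer Polyeder}, Math. Ann. 77 (1916), 466--473.
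\bibitem[DK]{DK} J. J. Duistermaat and W. van der Kallen, \emph{Constant terms in powers of a Laurent polynomial}, Indag. Math. 9 (1998), 221--231.
\bibitem[FS]{FS} P. Flajolet and R. Sedgewick, \emph{Analytic Combinatorics}, Cambridge University Press, 2009.
\bibitem[Ga]{Ga} S. Garoufalidis, \emph{$G$-functions and multisum versus holonomic sequences}, Adv. Math. 220 (2009), 1945--1955.
\bibitem[GV]{GV} S. Garoufalidis and R. van der Veen, \emph{Asymptotics of classical spin networks}, with an appendix by D. Zagier, Geom. Topol. 17 (2013), 1--37, arXiv:0902.3113.
\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem[HMM]{HMM} H. Houdrouge, B. Miraftab and P. Morin, \emph{$2$-dimensional unit vector flows}, arXiv:2602.21526.
\bibitem[Ja]{Ja} K. Jain, \emph{Unit vector flows}, Open Problem Garden, 2007.
\bibitem[Lip]{Li} L. Lipshitz, \emph{The diagonal of a $D$-finite power series is $D$-finite}, J. Algebra 113 (1988), 373--378.
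\bibitem[Lis]{Lis} M. Lis, \emph{Zeros of planar Ising models via flat $\mathrm{SU}(2)$ connections}, arXiv:2409.19639.
\bibitem[Mi]{Mi} J. Milnor, \emph{Morse Theory}, Princeton University Press, 1963.
\bibitem[PW]{PW} R. Pemantle and M. Wilson, \emph{Asymptotics of multivariate sequences I: smooth points of the singular variety}, J. Combin. Theory Ser. A 97 (2002), 129--161.
\bibitem[Ro]{Ro} J. Roberts, \emph{Classical $6j$-symbols and the tetrahedron}, Geom. Topol. 3 (1999), 21--66.
\bibitem[Ul]{Ul} N. Ulyanov, \emph{Graph Puzzles II.1: Counterexamples to Jain's second unit vector flows conjecture}, arXiv:2603.23328.
\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976), 295--312.
\bibitem[We]{We} B. Westbury, \emph{A generating function for spin network evaluations}, Banach Center Publ. 42 (1998), 447--456.
\end{thebibliography}
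\end{document}
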